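\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{conjecture}{Conjecture BPC}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\tp}{^{\top}}
\newcommand{\ind}{\perp\!\!\!\perp}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The computational cost of exhaustive dimension reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Extensions of sliced inverse regression (SIR), such as model-based SIR, aim to recover the whole central subspace whatever the form of the regression. We ask how many observations this takes in polynomial time, when there are $p$ Gaussian predictors, $s$ of them relevant, and the signal strength $\rho$ decreases as a power of $p$. Assuming the bipartite planted clique conjecture, we prove a lower bound for every link, every structural dimension and every polynomial-time method. For a single index with generative exponent $k$ and $\rho^{2}\le 1/\min(s,\sqrt p)$, the required sample size is $\max\{s,\min(s,\sqrt p)^k\}\rho^{-2k}$ up to factors $p^{o(1)}$, against $s\rho^{-2k}$ with unlimited computation. For several indices we obtain a max--min formula, attained by an iterated form of SIR, which is exact in the same range of $\rho$ if $s\le\sqrt p$, and in a smaller range otherwise. Thresholds with $k\ge3$ were previously supported by lower bounds for restricted classes of algorithms. The case of constant $\rho$ remains open.
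\end{abstract}

\section{Introduction}

Sufficient dimension reduction looks for a few linear combinations of the predictors $X\in\R^p$ which carry all that $X$ has to say about a response $Y$. If $Y\ind X\mid B\tp X$ for a $(p\times d)$ matrix $B$, the columns of $B$ span a \textit{dimension-reduction subspace}. When one such subspace lies in all the others it is the \textit{central subspace}, and its dimension is the \textit{structural dimension} (Cook, 1998). A method is \textit{exhaustive} if it recovers all of the central subspace.

Sliced inverse regression (SIR; Li, 1991) misses directions along which the dependence is symmetric. Sliced average variance estimation (Cook and Weisberg, 1991) and directional regression (Li and Wang, 2007) add second inverse moments. Model-based SIR (MSIR; Scrucca, 2011) fits a Gaussian mixture in each slice, and so is not tied to any order of moments. The hope behind these proposals is a practical method which finds every direction about as cheaply as SIR finds a linear trend. Scrucca (2011) lists high-dimensional predictors among the open issues.

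Recent work suggests that there is no such method. Damian et al.\ (2024) defined the \textit{generative exponent} $k$ of a single-index model as the first order at which an inverse moment depends on $Y$. They showed that about $p^{k/2}$ observations are needed by statistical query algorithms and by low-degree polynomials. There are analogues for sparse directions (Chen et al., 2025) and for several indices (Damian, Lee and Bruna, 2025; Diakonikolas et al., 2025; Latourelle-Vigeant and Misiakiewicz, 2026). These bounds concern restricted classes of algorithms.

A bound for all efficient algorithms is usually obtained by reduction from a problem believed to be hard, as in Berthet and Rigollet (2013). The reductions known to us are of two kinds. Variants of planted clique give gaps from $s$ to $s^2$ in $s$-sparse problems: SIR with unknown covariance (Tan, Shi and Yu, 2020), mixtures of regressions (Brennan and Bresler, 2020), and generalized linear models with even links (Lou, Bresler and Pananjady, 2025). Lattice problems give hardness for periodic links whose frequency grows with $p$ (Bruna et al., 2021; Song, Zadik and Bruna, 2021). Neither kind gives the thresholds $p^{k/2}$ or $s^k$ for $k\ge3$.

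In this paper we derive these thresholds, and their multi-index form, from the bipartite planted clique conjecture. The link is arbitrary. The signal is required to decrease with $p$, as is also allowed in the minimax theory of SIR (Lin et al., 2021). Section 2 states the main theorem and gives an estimator. Section 3 contains the reduction, which is the main contribution. Section 4 treats unlimited computation, and Section 5 the determination of the dimension. The last section describes what is left open.

\section{Exhaustive inverse regression}

\subsection{Motivation}

A \textit{link} is the law $\Pi$ of a pair $(T,Y)$, with $T\sim N_d(0,I)$ and $Y$ real. Write $P_V$ for the orthogonal projection onto $V$. We assume only that $Y\ind T\mid P_VT$ fails for every proper subspace $V$ of $\R^d$. We observe $n$ independent copies of $(X,Y)$, where
\begin{equation}\label{model}
X\sim N_p(0,I),\qquad T=\rho B\tp X+\sqrt{1-\rho^2}\,\epsilon,\qquad (T,Y)\sim\Pi,\qquad Y\ind X\mid T,
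\end{equation}
and $\epsilon\sim N_d(0,I)$ is independent of $X$. The matrix $B$ belongs to the set $\mathcal B_s$ of $(p\times d)$ matrices with orthonormal columns and at most $s$ nonzero rows. The law of $(X,Y)$ is denoted by $\mathbb P_B$. Any regression on standard Gaussian predictors takes this form when the predictors are measured with independent Gaussian errors and reliability $\rho^2$ (cf.\ Carroll and Li, 1992). For $d=1$, it includes every model $Y=g(\beta\tp X+\epsilon)$.

The link is fixed and $p\to\infty$. For rational $\sigma\in(0,1]$, $\theta>0$ and $\alpha>0$, we set
\[
s=\lfloor p^{\sigma}\rfloor,\qquad \rho^2=p^{-\theta},\qquad n=\lfloor p^{\alpha}\rfloor,\qquad \mu=\min(\sigma,1/2).
\]
An estimator returns a projection $\widehat P$ of rank $d$. As in Scrucca (2011), its error is the spectral norm $\Delta=\|\widehat P-BB\tp\|$, the sine of the largest angle. It is \textit{consistent} if $\Delta\to0$ in probability, uniformly over $\mathcal B_s$. It is \textit{weakly exhaustive} if there is $c>0$ such that $\Pr(\Delta\le1-c)\ge c$ for all $B\in\mathcal B_s$ and all large $p$.

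\paragraph{Example} The link $Y=T_1+T_2^2$ is the motivating example for MSIR. The first direction shows in the first inverse moment, and the second direction in the second. For $Y=\sign(T_1\cdots T_d)$, nothing shows below order $d$. We want to know what a direction costs when it appears so late.

\subsection{Sample size thresholds}

Let $\He_j=(-1)^j(j!)^{-1/2}\gamma^{-1}\nabla^j\gamma$ be the Hermite tensor of order $j$, where $\gamma$ is the standard Gaussian density. Its entries are nonzero multiples of the orthonormal Hermite polynomials $\psi_\kappa$ with $|\kappa|=j$, and $\E\langle F,\He_j(X)\rangle^2\le\|F\|_F^2$. The Hermite generating function gives $\E(\He_j(X)\mid T)=\rho^jB^{\otimes j}\He_j(T)$. Hence, for bounded $f$,
\begin{equation}\label{moment}
\E[f(Y)\He_j(X)]=\rho^jB^{\otimes j}\,\E[f(Y)\He_j(T)].
\end{equation}
For a tensor $\Gamma$ of order $j$ on $\R^d$, let $\Gamma^{(1)}$ be its $(d\times d^{j-1})$ unfolding.

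\begin{definition}
For $j\ge1$, let $\mathcal E_j$ be the linear space of tensors $\E[f(Y)\He_j(T)]$ with $f$ bounded. Let $U_j$ be the span of the columns of all $\Gamma^{(1)}$ with $\Gamma\in\mathcal E_1\cup\dots\cup\mathcal E_j$, and $U_0=\{0\}$. Put
\[
k_0=\min\{j:U_j\ne\{0\}\},\qquad k=\min\{j:U_j=\R^d\}.
\]
A pair $(j,b)$ with $1\le b\le j$ is \textit{active} at a proper subspace $V$ of $\R^d$ if
\[
\Gamma(u_1,\dots,u_{j-b},w_1,\dots,w_b)\ne0
\]
for some $\Gamma\in\mathcal E_j$, $u_i\in V$ and $w_i\in V^\perp$. The \textit{cost} of the pair is $j\theta+\max(b\mu,\sigma)$.
\end{definition}

Thus $j$ is the order of an inverse moment, and $b$ counts the arguments which are still unknown once $V$ has been found. For $d=1$, $k=k_0$ is the generative exponent.

\begin{proposition}\label{basic}
(a) Some pair $(i,b)$ with $i\le j$ is active at $V$ if and only if $U_j\not\subseteq V$.
(b) $k$ is finite, and the central subspace of \eqref{model} is spanned by $B$.
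(c) For every $j_{\max}$ there are slices $S_1,\dots,S_H$ of the real line such that the tensors $\Gamma_{jh}=\E[\one\{Y\in S_h\}\He_j(T)]$, $h\le H$, span $\mathcal E_j$ for all $j\le j_{\max}$.
\end{proposition}

\begin{proof}
(a) $U_j\not\subseteq V$ means that $\Gamma(w,\cdot,\dots,\cdot)\ne0$ for some $w\in V^\perp$ and some $\Gamma\in\mathcal E_i$, $i\le j$. Split the other arguments along $V\oplus V^\perp$ and use the symmetry of $\Gamma$.

(b) If $V=\bigcup_jU_j$ were proper, no pair would be active at $V$. The Hermite series of every $\E(f(Y)\mid T)$ would then involve only $P_VT$, contrary to our assumption. Next, if $W$ is a dimension-reduction subspace, the left side of \eqref{moment} lies in $W^{\otimes j}$. So $W\supseteq BU_k=B\R^d$, and $B\R^d$ is itself such a subspace.

(c) If $F$ is orthogonal to $\E[\one\{Y\le y\}\He_j(T)]$ for all $y$, then $\E(\langle F,\He_j(T)\rangle\mid Y)=0$, so $F\perp\mathcal E_j$. These tensors therefore span $\mathcal E_j$, and finitely many of them suffice. Cut the line at the corresponding points $y$.
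\end{proof}

We define three exponents:
\begin{align*}
\alpha_0&=k\theta+\sigma,\\
\alpha_+&=\max_{V\ne\R^d}\ \min_{(j,b)\text{ active at }V}\ \{j\theta+\max(b\mu,\sigma)\},\\
\alpha_-&=\max_{V\ne\R^d}\ \min_{(j,b)\text{ active at }V}\ \{j\theta+b\min(\mu,\theta)\}.
\end{align*}
At every $V$ some pair with $j\le k$ is active. Since $\theta>0$, only finitely many pairs matter, and the extrema are attained.

The hardness assumption concerns an $(N\times q)$ matrix. Under the null hypothesis its entries are independent fair signs. Under the alternative, uniformly chosen sets of $K$ rows and $m$ columns are drawn, and the entries in their intersection are replaced by $+1$.

\begin{conjecture}
Let $N,q\to\infty$, each bounded by a power of the other, with $K\le N^{1/2-\varepsilon}$ and $m\le q^{1/2-\varepsilon}$ for a fixed $\varepsilon>0$. Then no randomized polynomial-time test has both error probabilities tending to zero.
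\end{conjecture}

This is a weak form of the bipartite planted clique conjecture of Brennan and Bresler (2020), which covers $K=o(\sqrt N)$ and $m=o(\sqrt q)$. As is customary for reductions to continuous data, we do not track finite precision. Arithmetic, symmetric eigendecompositions, and draws from the normal law and from $\Pi$ are treated as exact and efficient, both in the conjecture and below. All procedures may depend on $\Pi,\sigma,\theta,\alpha$. The lower bounds therefore hold even when the link is known.

\begin{theorem}\label{main}
For every link the following hold.
\begin{enumerate}
\item[(i)] If $\alpha>\alpha_+$, there is a consistent polynomial-time estimator.
\item[(ii)] If $\alpha<\alpha_-$ and Conjecture BPC holds, no polynomial-time estimator is weakly exhaustive.
\item[(iii)] With unlimited computation, there is a consistent estimator if $\alpha>\alpha_0$, and no weakly exhaustive estimator if $\alpha<\alpha_0$.
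\item[(iv)] Let $\theta\ge\mu$, and suppose that $d=1$, or $\sigma\le1/2$, or $\theta\ge(k-1)\mu$. Then $\alpha_+=\max(\alpha_0,\alpha_-)$, so that under Conjecture BPC $\alpha_+$ is the exact polynomial-time threshold.
\end{enumerate}
\end{theorem}

Parts (i), (ii) and (iii) are proved in Sections 2.4, 3 and 4.

\begin{proof}[Proof of (iv)]
Clearly $\alpha_+\ge\alpha_-$, and the choice $V=U_{k-1}$ shows that $\alpha_+\ge\alpha_0$. If $d=1$, then $\alpha_+=k\theta+\max(k\mu,\sigma)$ and $\alpha_-=k\theta+k\mu$. If $\sigma\le1/2$, the definitions of $\alpha_+$ and $\alpha_-$ agree.

Now let $\theta\ge(k-1)\mu$, and let $(j,b)$ be the lexicographically smallest pair active at $V$. If $j<k$, its cost is at most $(k-1)\theta+(k-1)\mu+\sigma\le\alpha_0$. If $j=k$, every active pair $(j',b')$ with $j'>k$ has $j'\theta+b'\mu\ge k\theta+k\mu$. Hence $k\theta+b\mu\le\alpha_-$, and the cost of $(j,b)$ is at most $\max(\alpha_0,\alpha_-)$.
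\end{proof}

\paragraph{Example (continued)} Let $\theta\ge\mu$. For $Y=T_1+T_2^2$, the pair $(1,1)$ is active unless $V$ is the first axis. At that $V$ the pair $(2,2)$ is active, and by symmetry $b$ is always even. Up to factors $p^{o(1)}$, the threshold is $\min(s^2,p)\rho^{-4}$ in polynomial time and $s\rho^{-4}$ in unlimited time.

For $Y=\sign(T_1\cdots T_d)$ with $d\ge2$ and $s=p$, both maxima are attained at $V=\{0\}$, and the two thresholds are $p^{d/2}\rho^{-2d}$ and $p\rho^{-2d}$. Their ratio is an arbitrarily large power of $p$. The same happens with one index, since every $k$ occurs for some smooth link (Damian et al., 2024). This loss applies to every efficient method, including MSIR with polynomially many components and EM iterations.

\subsection{Estimation}

The estimator is a sliced, sample-splitting version of the sequential spectral method of Damian, Lee and Bruna (2025), which builds on the tensor unfolding of Zheng and Tomioka (2015). Thresholding is added for the sparse case.

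Take slices as in Proposition~\ref{basic}(c), with $j_{\max}=\lfloor\alpha_+/\theta\rfloor$. For a $(d\times d)$ matrix $P$, define the kernel matrix
\[
M_{jb}(P)=\sum_{h=1}^H\Gamma_{jh}^{(1)}\big(P^{\otimes(j-b)}\otimes I^{\otimes(b-1)}\big)\big(\Gamma_{jh}^{(1)}\big)\tp .
\]
Up to slice weights, $M_{11}$ is the SIR kernel. Start with $V_0=\{0\}$. Given $V_t\ne\R^d$, choose a pair $(j,b)$ of least cost among those active at $V_t$, and let $V_{t+1}$ be the column space of $P_{V_t}+M_{jb}(P_{V_t})$. Since the pair is active, $w\tp M_{jb}(P_{V_t})w>0$ for some $w\perp V_t$. So the dimension increases, and $\R^d$ is reached in at most $d$ steps.

Split the sample into $2d$ batches of size $\lfloor n/2d\rfloor$ and put $\widehat P_0=0$. Step $t$, with its pair $(j,b)$, is as follows.
\begin{enumerate}
\item For each slice $h$ and each tuple $u=(u_1,\dots,u_{j-b})$ from an orthonormal basis of the range of $\widehat P_t$, let $W_{hu}$ be the $(p\times p^{b-1})$ unfolding of $\one\{Y\in S_h\}\He_j(X)(u_1,\dots,u_{j-b},\cdot,\dots,\cdot)$. Compute its averages $\widehat C_{hu}$ and $\widehat C'_{hu}$ over two unused batches.
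\item If $b=1$ or $\sigma\le1/2$, obtain $\widetilde C_{hu}$ from $\widehat C_{hu}$ by zeroing the entries of modulus at most $\lambda=p^{\varepsilon}n^{-1/2}$, where $\varepsilon=(\alpha-\alpha_+)/4$. Put $\widehat M=\sum_{h,u}\widetilde C_{hu}\widetilde C_{hu}\tp$.
\item Otherwise, let $\widehat M$ be the symmetric part of $\sum_{h,u}\widehat C_{hu}(\widehat C'_{hu})\tp$.
\item Let $\widehat P_{t+1}$ project onto the leading $\dim V_{t+1}$ eigenvectors of $\widehat P_t+\rho^{-2j}\widehat M$.
\end{enumerate}
The link enters only through the slices and a finite list of integers.

\subsection{Consistency of the estimator}

We use two standard inequalities, here and later. By hypercontractivity, a polynomial $f$ of degree $j$ in standard Gaussian variables satisfies $\|f\|_{L^l}\le(l-1)^{j/2}\|f\|_{L^2}$ for $l\ge2$. By Tropp (2016, Theorem I), a sum $\Xi=\sum_i\Xi_i$ of independent centered $(d_1\times d_2)$ matrices satisfies
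\begin{equation}\label{tropp}
\E\|\Xi\|^2\le C\log^2(d_1+d_2)\Big\{\|\E\,\Xi\Xi\tp\|+\|\E\,\Xi\tp\Xi\|+\E\max_i\|\Xi_i\|^2\Big\}
\end{equation}
with an absolute constant $C$. The expected maximum of $n$ copies of a nonnegative variable is at most $n^{1/l}$ times its $L^l$ norm. Constants $C$, $C_l$ never depend on $p$ or $B$.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
We show by induction that $\|\widehat P_t-BP_{V_t}B\tp\|\to0$ in probability, uniformly in $B$. Condition on $\widehat P_t$. By \eqref{moment}, $C_{hu}=\E W_{hu}$ has at most $s^b$ nonzero entries, $\|C_{hu}\|_F\le C\rho^j$, and
\begin{equation}\label{kernel}
\sum_{h,u}C_{hu}C_{hu}\tp=\rho^{2j}B\,M_{jb}(B\tp\widehat P_tB)\,B\tp .
\end{equation}
The number of terms is bounded. Moreover, for every matrix $F$,
\begin{equation}\label{lin}
\|\langle F,W_{hu}-C_{hu}\rangle\|_{L^l}\le C_l\|F\|_F .
\end{equation}
We claim that $\widehat M$ differs from \eqref{kernel} by $o_P(\rho^{2j})$ in spectral norm.

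In case 2 the cost of the pair is $j\theta+b\sigma\le\alpha_+$. By \eqref{lin} and the Marcinkiewicz--Zygmund inequality, each entry of $\widehat C_{hu}-C_{hu}$ has $L^l$ norm at most $C_ln^{-1/2}$. Taking $l$ large, all these entries are at most $\lambda$ in modulus with probability tending to one. Then $\|\widetilde C_{hu}-C_{hu}\|_F^2\le4s^b\lambda^2=o(\rho^{2j})$, which proves the claim.

In case 3 we have $b\ge2$ and $\alpha>j\theta+b/2$, so $n\ge p$. Write $\Xi=\widehat C_{hu}-C_{hu}$ and $\Xi'=\widehat C'_{hu}-C_{hu}$. Let $F$ be a fixed matrix with $p^{b-1}$ columns and polynomially many rows, and apply \eqref{tropp} to $\Xi F\tp$. By \eqref{lin}, the three terms are at most $C\|F\|_F^2/n$, $Cp\|F\|^2/n$ and $C_ln^{1/l-2}p\|F\|_F^2$. Hence
\[
\E\|\Xi F\tp\|^2\le p^{o(1)}n^{-1}\big(\|F\|_F^2+p\|F\|^2\big),
\]
and the same holds for $\Xi'$. The choice $F=I$ gives $\E\|\Xi'\|^2\le p^{b-1+o(1)}/n$, and \eqref{lin} gives $\E\|\Xi'\|_F^2\le Cp^b/n$. Taking $F=\Xi'$, which is independent of $\Xi$, and then $F=C_{hu}$, we obtain
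\[
\E\|\Xi(\Xi')\tp\|^2\le p^{b+o(1)}n^{-2},\qquad \E\|\Xi C_{hu}\tp\|^2\le p^{1+o(1)}\rho^{2j}n^{-1}.
\]
Both are $o(\rho^{4j})$, which proves the claim.

Since $M_{jb}$ is continuous, the matrix in step 4 is within $o_P(1)$ of $B\{P_{V_t}+M_{jb}(P_{V_t})\}B\tp$. The latter has range $BV_{t+1}$, and its nonzero eigenvalues are positive constants. The Davis--Kahan theorem completes the induction.
\end{proof}

\section{A lower bound for all efficient methods}

The reduction has two stages. Products of columns turn the planted matrix into noisy observations of all low-degree monomials in the indicator of the planted column set. The likelihood ratio of \eqref{model} is, up to a negligible remainder, linear in these monomials. It can therefore be evaluated with noise at many points, and noisy evaluations suffice for rejection sampling.

The passage from a Gaussian vector to regression observations is classical in asymptotic equivalence (Brown and Low, 1996). Gaussian cloning and rejection kernels are used in Brennan, Bresler and Huleihel (2018), and reductions from a Gaussian source are developed in Lou, Bresler and Pananjady (2025). For sharper normal approximations of moment tensors than we need, see Mikulincer (2022) and De and Kunisky (2026).

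\subsection{The likelihood ratio}

Let $\E_0$ denote expectation when $(T,Y)\sim\Pi$ is independent of $X\sim N_p(0,I)$. By Mehler's formula, the density of $(T,Y,X)$ in \eqref{model} relative to this law is $\sum_\kappa\rho^{|\kappa|}\psi_\kappa(T)\psi_\kappa(B\tp X)$, the series converging in $L^2$. So the relative density of $(X,Y)$ is
\begin{equation}\label{lr}
L_B=\sum_\kappa\rho^{|\kappa|}\zeta_\kappa(Y)\psi_\kappa(B\tp X),\qquad \zeta_\kappa(Y)=\E(\psi_\kappa(T)\mid Y).
\end{equation}

Fix a proper subspace $V$, of dimension $v$, and put $r=d-v$. Since $\mathcal B_s$ is invariant under rotations of $\R^d$, we may assume that $V$ is spanned by the first $v$ axes. Write $\kappa=(a,c)$, where $a$ has $v$ entries and $c$ has $r$. Then $(j,b)$ is active at $V$ exactly when $\zeta_\kappa\not\equiv0$ for some $\kappa$ with $|\kappa|=j$ and $|c|=b$.

We consider matrices $B$ whose first $v$ columns are the coordinate vectors $e_1,\dots,e_v$. Let $T_0$ and $X_0$ be the first $v$ coordinates of $T$ and $X$. The terms with $c=0$ in Mehler's series sum to
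\[
\Lambda=(1-\rho^2)^{-v/2}\exp\left\{\frac{2\rho\,T_0\tp X_0-\rho^2(|T_0|^2+|X_0|^2)}{2(1-\rho^2)}\right\}.
\]
Let $Q$ be the law with relative density $\Lambda$. To sample from it, draw $(T,Y)\sim\Pi$, draw $X_0\sim N_v(\rho T_0,(1-\rho^2)I)$, and take the other coordinates of $X$ to be independent standard normals. Its $(X,Y)$-marginal, denoted by $\mathbb Q_V$, is a regression of structural dimension at most $v$.

Since $|\log\Lambda|\le C\rho(1+|T_0|^2+|X_0|^2)$ and $\rho\to0$, for each fixed $l$ and all large $p$ we have
\begin{equation}\label{neg}
\E_0\Lambda^{-l}\le C_l .
\end{equation}
By Cauchy--Schwarz it follows that $\E_Q|f/\Lambda|^l\le C_l(\E_0|f|^{2l})^{1/2}$ for all $f$.

\subsection{From the planted matrix to a Gaussian vector}

Fix an integer $D$. Let $\mathcal A$ be the family of nonempty subsets of $\{1,\dots,q\}$ with at most $D$ elements, and $\omega=|\mathcal A|$. For a set $J$ of columns, let $\xi_J=(\one\{A\subseteq J\})_{A\in\mathcal A}$.

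\begin{proposition}\label{gauss}
Let $N=\omega^4$, $K\le\sqrt N$ and $\delta=K/(2\sqrt N)$. A polynomial-time map sends the $(N\times q)$ matrix to a pair $(Z,Z')$ within total variation $O(\omega^{-1/2})$ of two independent $N(\delta\xi,I)$ vectors. Here $\xi=0$ under the null hypothesis, and $\xi=\xi_J$ under the alternative, given the planted column set $J$.
\end{proposition}

\begin{proof}
For a row $y$, put $\chi(y)=(\prod_{u\in A}y_u)_{A\in\mathcal A}$, a vector of length $\sqrt\omega$. Given the planted sets, the rows $y^1,\dots,y^N$ are independent. For an unplanted row, $\chi$ has mean zero and covariance $I$. For a planted row, it has mean $\xi_J$. Put $Z_0=N^{-1/2}\sum_i\chi(y^i)+G$, with $G\sim N(0,I)$.

For measurable $f$ with values in $[0,1]$, the function $z\mapsto\E f(z+G)$ has second and third derivatives along unit vectors bounded by an absolute constant. Following Lindeberg, replace the $\chi(y^i)$ one at a time by $N(\E\chi(y^i),I)$ vectors. By Taylor's formula, an unplanted row changes $\E f(Z_0)$ by $O((\omega/N)^{3/2})$, because two moments agree. A planted row changes it by $O(\omega/N)$, because the means agree. The total variation distance from $Z_0$ to $N(2\delta\xi,2I)$ is thus $O(\omega^{3/2}N^{-1/2}+K\omega/N)=O(\omega^{-1/2})$. Return $(Z_0\pm\sqrt2\,G')/2$, with an independent $G'\sim N(0,I)$.
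\end{proof}

\subsection{From the Gaussian vector to a regression sample}

Suppose that
\begin{equation}\label{below}
\alpha<\min_{(j,b)\text{ active at }V}\{j\theta+b\min(\mu,\theta)\}.
\end{equation}
Only finitely many pairs have $j\theta\le\alpha+1$. We can therefore choose rational $\nu,\eta>0$ with
\begin{equation}\label{choice}
2\eta<\nu,\qquad \nu+10\eta\le\min(\mu,\theta),\qquad \alpha+9\eta\le j\theta+b\nu\quad\text{for all $(j,b)$ active at $V$.}
\end{equation}
Put $m=\lceil p^\nu\rceil$ and $q=\lceil p^{2\nu+\eta}\rceil$. For large $p$ we have $v+rq\le p$ and $v+rm\le s$.

After $X_0$, mark off $r$ blocks $X_1,\dots,X_r$ of $q$ coordinates each. For $J\subseteq\{1,\dots,q\}$ with $|J|=m$, let $B_J$ have first columns $e_1,\dots,e_v$, and let its column $v+i$ equal $m^{-1/2}$ at the positions $J$ of block $i$ and zero elsewhere. Then $B_J\in\mathcal B_s$.

\begin{proposition}\label{sample}
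Let $n_1=n\lceil\log p\rceil$, let $\delta\ge p^{-\eta}$ be known, and let $D$ be a sufficiently large constant. A polynomial-time map sends $Z\sim N(\delta\xi,I)$ to $n_1$ pairs $(X,Y)$. Their joint law is within total variation $o(1)$ of $\mathbb Q_V^{\otimes n_1}$ if $\xi=0$, and of $\mathbb P_{B_J}^{\otimes n_1}$ if $\xi=\xi_J$, uniformly over $|J|=m$.
\end{proposition}

\begin{proof}
\textit{Step 1: linearization.} Let $\mathcal K$ be the finite set of $\kappa=(a,c)$ with $c\ne0$, $|\kappa|\le D$ and $\zeta_\kappa\not\equiv0$. Put
\[
R_J=\sum_{\kappa\in\mathcal K}\rho^{|\kappa|}\psi_\kappa(T)\psi_\kappa(B_J\tp X).
\]
The terms left out because $\zeta_\kappa\equiv0$ do not appear in \eqref{lr}. By orthogonality,
\begin{equation}\label{tail}
\E_0\big|L_{B_J}-\E_0(\Lambda+R_J\mid X,Y)\big|\le\Big(\sum_{|\kappa|>D}\rho^{2|\kappa|}\Big)^{1/2}\le C\rho^{D+1}.
\end{equation}
For a unit vector $w$, the Hermite addition formula reads $\psi_i(w\tp x)=\sum_{|\pi|=i}(i!/\pi!)^{1/2}w^\pi\psi_\pi(x)$. Applied in each block, it gives, for $\kappa\in\mathcal K$,
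\[
\psi_\kappa(B_J\tp X)=m^{-|c|/2}\psi_a(X_0)\sum_{A\in\mathcal A,\,A\subseteq J}g_{c,A},\qquad
g_{c,A}=\sum_{\pi_1,\dots,\pi_r}\ \prod_{i=1}^r\Big(\frac{c_i!}{\pi_i!}\Big)^{1/2}\psi_{\pi_i}(X_i).
\]
The last sum runs over multi-indices $\pi_i$ of length $q$, with $|\pi_i|=c_i$, whose supports have union exactly $A$. It has a bounded number of terms, is empty if $|A|>|c|$, and does not depend on $J$. Define a vector $\varphi=(\varphi_A)_{A\in\mathcal A}$, computable from $(T,X)$, by
\[
\varphi_A=\Lambda^{-1}\sum_{\kappa=(a,c)\in\mathcal K}\rho^{|\kappa|}m^{-|c|/2}\psi_\kappa(T)\psi_a(X_0)\,g_{c,A}.
\]
Then $\varphi\tp\xi_J=R_J/\Lambda$ for every $J$ of size $m$.

\smallskip\noindent\textit{Step 2: the map.} Let $n_0=3n_1$ and $\tau=p^\eta$.
\begin{enumerate}
\item Draw $n_0$ independent proposals $(T,Y,X)$ from $Q$. Let $\Phi$ be the matrix whose rows are their vectors $\varphi\tp$, and put $\Psi=(\tau/\delta)\Phi$. Abort if $\|\Psi\|>1/2$.
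\item Compute $O=\Psi Z+(I-\Psi\Psi\tp)^{1/2}G$, with $G\sim N_{n_0}(0,I)$.
\item Accept proposal $i$ with probability $(1+[O_i/\tau])/2$, where $[\,\cdot\,]$ is truncation to $[-1,1]$.
\item Return $(X,Y)$ from the first $n_1$ accepted proposals. Abort if there are fewer.
\end{enumerate}
On aborting, the map returns an arbitrary sample.

\smallskip\noindent\textit{Step 3: the norm of $\Phi$.} Under $Q$, the blocks $X_1,\dots,X_r$ are standard normal and independent of $(T,Y,X_0)$. Different sets $A$ involve different nonconstant Hermite products in these blocks. Hence $\E_Q\varphi=0$ and $\E_Q\varphi\varphi\tp$ is diagonal. By \eqref{neg} and hypercontractivity,
\[
\|\varphi_A^2\|_{L^l(Q)}\le C_l\max\{\rho^{2|\kappa|}m^{-|c|}:\ \kappa\in\mathcal K,\ |c|\ge|A|\},
\]
where an empty maximum is zero. We bound this maximum in two ways. Since $(|\kappa|,|c|)$ is active, it is at most $p^{-\alpha-9\eta}$ by \eqref{choice}. Thus $n_0\|\E_Q\varphi\varphi\tp\|\le Cp^{-9\eta}\log p$. It is also at most $(\rho^2/m)^{|A|}$, so
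\[
\big\|\,|\varphi|^2\big\|_{L^l(Q)}\le C_l\sum_{i=1}^D(q\rho^2/m)^i\le C_l\,p^{\nu+\eta-\theta}\le C_l\,p^{-9\eta}.
\]
Apply \eqref{tropp} to $\Phi$, written as the sum of its rows. This gives $\E\|\Phi\|^2\le p^{-9\eta+o(1)}$. Since $\tau/\delta\le p^{2\eta}$, the probability that $\|\Psi\|>1/2$ tends to zero.

\smallskip\noindent\textit{Step 4: the law of the output.} Given proposals with $\|\Psi\|\le1/2$, the vector $O$ is exactly $N(\tau\Phi\xi,I)$. At a cost of $o(1)$ in total variation we may therefore pass to the experiment in which $O$ has this conditional law for all proposals. In that experiment, the proposals together with their decisions are independent and identically distributed.

Put $u=\varphi\tp\xi$. Given a proposal, the acceptance probability is $(1+u+e)/2$, where $e=\E_g[u+g/\tau]-u$ and $g\sim N(0,1)$. If $\xi=0$, then $u=e=0$, and accepted proposals have law $Q$.

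Let $\xi=\xi_J$. Then $u=R_J/\Lambda$, so $\E_Qu=\E_0R_J=0$ and $\|u\|_{L^l(Q)}\le C_l\rho$. Since $|[x]-x|\le|x|^l$,
\[
\E_Q|e|\le C_l(\rho+1/\tau)^l .
\]
The acceptance rate is $(1+\E_Qe)/2$, and an accepted proposal has relative density $(\Lambda+R_J+\Lambda e)/(1+\E_Qe)$. By \eqref{tail}, its $(X,Y)$-marginal is within total variation $C\rho^{D+1}+C_l(\rho+1/\tau)^l$ of $\mathbb P_{B_J}$. This is $o(1/n_1)$ when $D>2\alpha/\theta$ and $l$ is large.

In both cases the acceptance rate tends to $1/2$, so at least $n_1$ proposals are accepted with probability tending to one. Summing the errors over $n_1$ independent accepted proposals ends the proof.
\end{proof}

\subsection{From an estimator to a test}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Choose $V$ attaining $\alpha_-$, so that \eqref{below} holds. Take $m,q,D$ as above, $N=\omega^4$ and $K=\lceil2\sqrt N\,p^{-\eta}\rceil$. These parameters meet the conditions of Conjecture BPC, and $\delta\ge p^{-\eta}$.

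Suppose that a polynomial-time estimator is weakly exhaustive with constant $c$. Given the sign matrix, compute $(Z,Z')$ by Proposition~\ref{gauss}. Up to an error $o(1)$, we may treat the pair as exactly Gaussian. Apply Proposition~\ref{sample} to $Z$, split the output into $\lceil\log p\rceil$ samples of size $n$, and run the estimator on each to obtain projections $\widehat P^{(i)}$. Let $z\in\R^p$ have entries $Z'_{\{1\}},\dots,Z'_{\{q\}}$ in block $1$ and zeros elsewhere. Reject the null hypothesis if $\max_i|\widehat P^{(i)}z|>\log p$.

Under the null hypothesis $z=g$, where $g$ is a centered Gaussian vector with covariance at most $I$, independent of the $\widehat P^{(i)}$. Under the alternative, given $J$, we have $z=\delta\sqrt m\,\beta+g$, where $\beta$ is column $v+1$ of $B_J$. Each $|\widehat P^{(i)}g|^2$ is stochastically at most $\chi^2_d$. So $\max_i|\widehat P^{(i)}g|\le\log p$ with probability tending to one, and the size of the test tends to zero.

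Under the alternative, with probability at least $1-(1-c)^{\log p}-o(1)$, some run has $\Delta\le1-c$, and hence $|\widehat P^{(i)}\beta|\ge c$. Since $\delta\sqrt m\ge p^{\nu/2-\eta}$ is a positive power of $p$, the power tends to one. This contradicts the conjecture.
\end{proof}

When $s=p$, the conclusion also holds on average over a uniformly distributed $B$, because a random rotation of the predictors turns any fixed $B$ into a uniform one.

\section{Estimation with unlimited computing time}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Let $\alpha>\alpha_0$. Take slices as in Proposition~\ref{basic}(c), with $j_{\max}=k$, and a $p^{-1}$-net of $\mathcal B_s$ with $\exp\{O(s\log p)\}$ points. For a net point $B'$, put $R=(B')\tp B$. By \eqref{moment},
\[
\E\big[\one\{Y\in S_h\}\He_j((B')\tp X)\big]=\rho^jR^{\otimes j}\Gamma_{jh}.
\]
Estimate every entry by the median of $\lceil Cs\log p\rceil$ block means. The variances are at most one. For large $C$, the inequalities of Chebyshev and Hoeffding show that, with probability tending to one, all errors over the net are $O(\sqrt{s\log p/n})=o(\rho^k)$. We can therefore estimate
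\[
F(B')=\sum_{j\le k}\sum_h\|R^{\otimes j}\Gamma_{jh}\|_F^2
\]
uniformly over the net to within $o_P(1)$. A maximizer $\widehat B$ of the estimate satisfies $F(\widehat B)\ge F(B)-o_P(1)$.

The matrix $\Omega=\sum_{j\le k}M_{jj}(I)$ is positive definite, because $U_k=\R^d$. As $\|R\|\le1$, we have $F(B')\le\tr(R\tp R\,\Omega)$, while $F(B)=\tr\Omega$. Hence
\[
F(B)-F(B')\ge\lambda_{\min}(\Omega)\|I-R\tp R\|=\lambda_{\min}(\Omega)\|B'(B')\tp-BB\tp\|^2,
\]
and $\widehat B\widehat B\tp$ is consistent.

Now let $\alpha<\alpha_0$, and use Section 3.1 with $V=U_{k-1}$. Put $s'=\lfloor(s-v)/r\rfloor$. Give the last $r$ columns of $B$ independent fair entries $\pm(s')^{-1/2}$ on disjoint blocks of $s'$ coordinates following the first $v$. Let $L_0=\E_0(\Lambda\mid X,Y)$, the relative density of $\mathbb Q_V$. All pairs active at $V$ have $j\ge k$. By \eqref{lr}, Jensen's inequality and hypercontractivity,
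\[
\|L_B-L_0\|_{L^4}\le\sum_{|\kappa|\ge k}(3\rho)^{|\kappa|}\le C\rho^k,\qquad \E_0L_0^{-2}\le\E_0\Lambda^{-2}\le C.
\]
So $\mathrm{KL}(\mathbb P_B\,\|\,\mathbb Q_V)\le\E_0\{(L_B-L_0)^2/L_0\}\le C\rho^{2k}$.

Compare the joint law of $B$ and the sample with the law under which the sample comes from $\mathbb Q_V$ independently of $B$. The divergence is at most $Cn\rho^{2k}=o(s)$. Let $\beta$ be the last column of $B$. Under the second law, Hoeffding's inequality gives
\[
\Pr(|\widehat P\beta|\ge c)\le\varrho:=2d\exp\{-c^2s'/(2d)\}.
\]
By data processing, the probability of this event under the first law is at most $(o(s)+\log2)/\log(1/\varrho)$, which tends to zero. The event contains $\{\Delta\le1-c\}$, so no estimator is weakly exhaustive.
\end{proof}

\section{Determination of the structural dimension}

Sequential tests and information criteria for $d$ meet the same obstacle. The first question they must answer is whether $Y$ is independent of $X$, and for this question the threshold is exact throughout the range $\theta\ge\mu$. Call a test consistent if both its error probabilities tend to zero, uniformly over $\mathcal B_s$.

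\begin{theorem}
(i) Under Conjecture BPC, if $\alpha<\alpha_-$, there is a regression of structural dimension less than $d$ which no polynomial-time test consistently distinguishes from \eqref{model}.

(ii) There is a consistent polynomial-time test of $Y\ind X$ against \eqref{model} if $\alpha>k_0(\theta+\mu)$. Under Conjecture BPC, there is none if $\theta\ge\mu$ and $\alpha<k_0(\theta+\mu)$.
\end{theorem}

\begin{proof}
Whenever \eqref{below} holds, Propositions~\ref{gauss} and~\ref{sample}, with the parameters of Section 3.4, turn a consistent test of $\mathbb Q_V$ against \eqref{model} into one for the planted matrix. A subspace attaining $\alpha_-$ gives (i). For $V=\{0\}$, the law $\mathbb Q_V$ makes $Y$ independent of $X$, and the active pairs are $(j,j)$ with $\mathcal E_j\ne\{0\}$. This gives the negative half of (ii).

For the positive half, form $\widehat C_h$ and $\widehat C'_h$ as in Section 2.3, with $j=b=k_0$. Their mean $C_h$ is zero under independence, while under \eqref{model} we have $\sum_h\|C_h\|_F^2=c\rho^{2k_0}$ for a constant $c>0$.

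If $\sigma\le1/2$, some entry of some $C_h$ has modulus at least a constant times $\rho^{k_0}s^{-k_0/2}$. This exceeds $2p^\varepsilon n^{-1/2}$ for small $\varepsilon>0$ and large $p$. Reject when some entry of some $\widehat C_h$ exceeds $p^\varepsilon n^{-1/2}$ in modulus. The entrywise bound of Section 2.4, which holds under both hypotheses, gives consistency.

If $\sigma>1/2$, reject when $\sum_h\langle\widehat C_h,\widehat C'_h\rangle>c\rho^{2k_0}/2$. By \eqref{lin}, the variance of this statistic under either hypothesis is $O(\rho^{2k_0}/n+p^{k_0}/n^2)=o(\rho^{4k_0})$.
\end{proof}

\section{Concluding remarks}

With Gaussian predictors and unlimited computation, the central subspace of every link can be recovered from about $s\rho^{-2k}$ observations. Under the bipartite planted clique conjecture, an efficient method pays instead a factor $\min(s,\sqrt p)$ for each unknown argument of the inverse moment which reveals a new direction. In the ranges of Theorem~\ref{main}(iv), iterated sliced moments attain the resulting exponent, and no more flexible model within the slices can improve it.

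The results determine exponents, and say nothing about logarithmic factors or constants. Two cases also remain open. When $d>1$, $\sigma>1/2$ and $\mu\le\theta<(k-1)\mu$, the bounds $\alpha_+$ and $\alpha_-$ may differ, by at most $\sigma-1/2$. When $\theta<\mu$, the lower bound holds with $\theta$ in place of $\mu$, and it gives nothing for constant $\rho$. The cause is Step 3 of Proposition~\ref{sample}, which needs $q\rho^2/m$ to be small. Formally setting $\theta=0$ and $\sigma=1$ in $\alpha_+$ gives the generative leap threshold of Damian, Lee and Bruna (2025). We do not know whether that endpoint follows from a standard hardness assumption.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Berthet, Q., Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. \textit{COLT}.

Brennan, M., Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. \textit{COLT}; arXiv:2005.08099.

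Brennan, M., Bresler, G., Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. \textit{COLT}; arXiv:1806.07508.

Brown, L.D., Low, M.G. (1996). Asymptotic equivalence of nonparametric regression and white noise. \textit{Ann. Statist.} 24.

Bruna, J., Regev, O., Song, M.J., Tang, Y. (2021). Continuous LWE. \textit{STOC}.

Carroll, R.J., Li, K.-C. (1992). Measurement error regression with unknown link: dimension reduction and data visualization. \textit{J. Amer. Statist. Assoc.} 87.

Chen, S., Wu, B., Lu, M., Yang, Z., Wang, T. (2025). Can neural networks achieve optimal computational-statistical tradeoff? An analysis on single-index model. \textit{ICLR}; arXiv:2606.15219.

Cook, R.D. (1998). \textit{Regression Graphics}. Wiley.

Cook, R.D., Weisberg, S. (1991). Discussion of Li (1991). \textit{J. Amer. Statist. Assoc.} 86.

Damian, A., Lee, J.D., Bruna, J. (2025). The generative leap: sharp sample complexity for efficiently learning Gaussian multi-index models. arXiv:2506.05500.

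Damian, A., Pillaud-Vivien, L., Lee, J.D., Bruna, J. (2024). Computational-statistical gaps in Gaussian single-index models. \textit{COLT}; arXiv:2403.05529.

De, D., Kunisky, D. (2026). Statistical-to-computational gaps in central limit theorems for high-dimensional tensors. arXiv:2611.15803.

Diakonikolas, I., Iakovidis, G., Kane, D.M., Ren, L. (2025). Algorithms and SQ lower bounds for robustly learning real-valued multi-index models. arXiv:2505.21475.

Latourelle-Vigeant, H., Misiakiewicz, T. (2026). Statistical-computational trade-offs in learning multi-index models via harmonic analysis. arXiv:2602.09959.

Li, B., Wang, S. (2007). On directional regression for dimension reduction. \textit{J. Amer. Statist. Assoc.} 102.

Li, K.-C. (1991). Sliced inverse regression for dimension reduction. \textit{J. Amer. Statist. Assoc.} 86.

Lin, Q., Li, X., Huang, D., Liu, J.S. (2021). On the optimality of sliced inverse regression in high dimensions. \textit{Ann. Statist.} 49.

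Lou, M., Bresler, G., Pananjady, A. (2025). Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250.

Mikulincer, D. (2022). A CLT in Stein's distance for generalized Wishart moments and higher-order tensors. \textit{Int. Math. Res. Not.}

Scrucca, L. (2011). Model-based SIR for dimension reduction. \textit{Comput. Statist. Data Anal.} 55; arXiv:1508.02186.

Song, M.J., Zadik, I., Bruna, J. (2021). On the cryptographic hardness of learning single periodic neurons. \textit{NeurIPS}.

Tan, K., Shi, L., Yu, Z. (2020). Sparse SIR: optimal rates and adaptive estimation. \textit{Ann. Statist.} 48.

Tropp, J.A. (2016). The expected norm of a sum of independent random matrices: an elementary approach. In \textit{High Dimensional Probability VII}. Birkh\"auser.

Zheng, Q., Tomioka, R. (2015). Interpolating convex and non-convex tensor decompositions via the subspace norm. \textit{NeurIPS}.

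\endgroup
\end{document}
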